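\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\usepackage{xcolor}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[framemethod=tikz]{mdframed}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Def}[thm]{Definition}
\newtheorem{obs}[thm]{Observation}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\gap}{\operatorname{gap}}
\renewcommand{\paragraph}[1]{\vspace{0.15cm}\noindent {\bf #1}:}

\title{Semi-Streaming for $(2-1/\polylog n)$-Approximate Weighted Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The best known single-pass semi-streaming algorithms for maximum weight matching, due to Paz and Schwartzman (SODA'17) and Ghaffari and Wajc (SOSA'19), are $(2+\eps)$-approximate. Assadi, Jiang and Xiang recently ruled out every constant ratio below $2$.

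We remove the $\eps$, and go below $2$. We give a deterministic single-pass algorithm for general weighted graphs with ratio $2-\Omega(1/\log^5 n)$, using $n\polylog n$ bits. In particular, greedy can be beaten by an inverse polylogarithmic term on unweighted graphs. Both bounds are optimal up to the exponents of the logarithms: no semi-streaming algorithm for the weighted problem has ratio $2-1/\log^{1/10}n$, and ratio $2$ requires $\Omega(n\log^{19/18}n)$ bits. We also show that ratio $2+\eps$ requires $\Omega(n\log n/\sqrt{\eps})$ bits.
\end{abstract}

\section{Introduction and Related Work}
Matching has been a central problem of the \emph{semi-streaming} model since Feigenbaum et al.~\cite{FKMSZ05} defined it. In an unweighted graph, a greedy maximal matching is a $2$-approximation and needs almost no memory beyond the output. Much of the later work asks whether this guarantee can be matched when edges have weights, and whether it can be improved at all. This paper concerns both questions.

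\medskip
\paragraph{MWM in the Semi-Streaming Model} The input is a simple graph $G=(V,E,w)$ on $n$ vertices, with edge weights $w_e\in[1,W]$. Its edges are presented once each, in adversarial order. After the last edge, the algorithm outputs a matching $M$. It is \emph{$\rho$-approximate} if $w(M^*)\le\rho\cdot w(M)$, where $M^*$ is a maximum weight matching (MWM). A semi-streaming algorithm may use $n\polylog n$ bits of memory. Space bounds in this section are stated for $W\le\poly(n)$. Throughout, $n$ is sufficiently large, $\log$ is to base $2$, $[t]=\{1,\dots,t\}$ and $x^+=\max\{x,0\}$.

\medskip
\paragraph{State of the Art} The ratio for MWM was reduced from $6$~\cite{FKMSZ05} to $5.828$~\cite{McG05}, $5.585$~\cite{Zel08}, $4.911+\eps$~\cite{ELMS11} and $4+\eps$~\cite{CS14}. Paz and Schwartzman~\cite{PS17} then obtained $2+\eps$, and Ghaffari and Wajc~\cite{GW19} lowered the space needed for this ratio to $O(n\log n\cdot\frac{\log(1/\eps)}{\eps})$ bits. As the space is at least linear in $1/\eps$, these results give ratio $2+1/\polylog n$ in the semi-streaming model, and do not reach the ratio of greedy.

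On the negative side, following~\cite{GKK12,Kap13,Kap21,AJX26a}, Assadi, Jiang and Xiang~\cite{AJX26b} proved that no semi-streaming algorithm has a \emph{constant} ratio below $2$, even on unweighted bipartite graphs. Tang and Zhang~\cite{TZ26} proved the same for online vertex cover under edge arrivals. What is left to determine is thus the lower-order term, starting with its sign. For online fractional matching under edge arrivals this term is known, and it is tiny: the optimal ratio is $2-\Theta(1/n)$~\cite{GKMSW19,Waj26}.

\medskip
\paragraph{Our Contribution} We show that the optimal ratio for MWM in the semi-streaming model is $2-1/\log^{\Theta(1)}n$, and that the space complexity of $2$-approximation is $n\log^{1+\Theta(1)}n$ bits. More precisely, we prove the following.
\begin{enumerate}
\item[(1)] A deterministic algorithm achieves ratio $2-\Omega(1/\log^5n)$ on general weighted graphs, using $O(n\log^{15}n)$ bits (Theorem~\ref{thm:main}). To our knowledge, an inverse polylogarithmic advantage over greedy is new even for unweighted bipartite graphs.
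\item[(2)] No semi-streaming algorithm, even a randomized one, achieves ratio $2-1/\log^{1/10}n$ (Theorem~\ref{thm:lower}).
\item[(3)] For $1/\log^{1/9}n\le\eps\le1/100$, ratio $2+\eps$ requires $\Omega(n\log n/\sqrt\eps)$ bits (Theorem~\ref{thm:lower}). So the $\eps$ in the theorem of Ghaffari and Wajc cannot be removed within their $O(n\log n)$ bits, and its cost must be polynomial in $1/\eps$.
\end{enumerate}
We do not determine the exponents of the logarithms. For constant $\eps$, the algorithm of~\cite{GW19} still uses the least space, and the gap between $1/\sqrt\eps$ and $\log(1/\eps)/\eps$ remains open. That algorithm is also faster: it spends constant time per edge, and ours spends polynomial time.

\medskip
\paragraph{Roadmap} Section~\ref{sec:basic} describes an algorithm for an unweighted fractional problem, and Section~\ref{sec:analysis} shows that its ratio is below $2$. These two sections contain the main idea. Section~\ref{sec:stream} derives the algorithm for general weighted graphs, and Section~\ref{sec:lower} proves the lower bounds.

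\section{An Algorithm for the Fractional Problem}\label{sec:basic}
\subsection{The Basic Algorithm}
Let $A$ and $B$ be disjoint sets of \emph{nodes}, with $|A|\le N$. Each node $p$ has a positive integer capacity $c_p$. A \emph{link} is a pair in $A\times B$, and some of the links arrive, one at a time. (We reserve the words vertex and edge for $G$.) A \emph{flow} assigns nonnegative values to the arrived links, with total at most $c_p$ at each node $p$. A vector $z\ge0$ on the nodes \emph{covers} the link $(p,q)$ if $z_p+z_q\ge1$, and its \emph{cost} is $\sum_pc_pz_p$. By weak duality, the total value of a flow is at most the cost of any vector that covers all arrived links.

We want to maintain a flow and a cover whose cost is less than twice the value of the flow. We start from the familiar water-filling method (see, e.g.,~\cite{WW15,GKMSW19}), and add one rule to it.

\begin{center}
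\begin{minipage}{0.95\linewidth}
\begin{mdframed}[hidealllines=true, backgroundcolor=gray!20]
\paragraph{Basic Algorithm} Divide the capacity of each node into $k$ levels. When a link arrives, add flow to it until the levels of its ends sum to more than $k$, or one end is full. Whenever a short path of flow-carrying links joins two nodes on opposite sides whose levels sum to much less than $k$, augment along this path.
\end{mdframed}
\end{minipage}
\end{center}

The relative loads of the nodes form a cover that costs exactly twice the flow. Since we stop only when the sum of levels \emph{exceeds} $k$, this cover has slack at all nodes that are neither empty nor full. The purpose of the augmentations is to guarantee that there are many such nodes.

\subsection{The Algorithm with Tokens}
To make this precise, we set
\begin{equation}\label{eq:params}
L=\lceil\log N\rceil+3,\qquad g=144L^2,\qquad h=g+1,\qquad k=24h\lceil\sqrt L\rceil=\Theta(\log^{2.5}N).
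\end{equation}
Each node $p$ has an integer counter $\phi_p$, initially zero, and its \emph{level} is $\ell_p=\lfloor\phi_p/c_p\rfloor$. Each link holds some \emph{tokens}, initially none. A token stands for $1/k$ units of flow that no augmentation has used.

\begin{Def}
A link $(p,q)$, arrived or not, is \underline{open} if $\ell_p+\ell_q\le k$ and $\ell_p,\ell_q<k$, and is \underline{closed} otherwise. A \underline{shortcut} is a simple path of fewer than $2L$ links, each holding a token, whose ends $p\in A$ and $q\in B$ satisfy $\ell_p+\ell_q\le k-g$.
\end{Def}

\begin{algorithm}[h]
\caption{Processing an Arriving Link $(p,q)$}\label{alg:basic}
\begin{algorithmic}[1]
\While{$(p,q)$ is open}
\State put a new token on $(p,q)$ and increment $\phi_p$ and $\phi_q$ \Comment{a direct step}
\If{there is a shortcut $P$, say with ends $p'$ and $q'$}
\State remove a token from each link of $P$ and increment $\phi_{p'}$ and $\phi_{q'}$ \Comment{a shortcut step}
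\EndIf
\EndWhile
\end{algorithmic}
\end{algorithm}

Algorithm~\ref{alg:basic} performs two kinds of \emph{steps}. Every step increments one counter in $A$ and one in $B$, and we call these two nodes its \emph{ends}. Both have level below $k$ before the step, so $\phi_p\le kc_p$ always holds. Levels never decrease, and closing an open link requires some level to increase. This gives our first observation.

\begin{obs}\label{obs:few}
A closed link stays closed. At most $k(|A|+|B|)$ links are open when they arrive, and only these ever hold tokens.
\end{obs}

\begin{obs}\label{obs:flow}
After $m$ steps, there is a flow of value $m/k$.
\end{obs}
\begin{proof}
For a direct step, add $1/k$ to the flow on its link. For a shortcut step, alternately add and subtract $1/k$ along $P$, starting with an addition. As $P$ has odd length, every step adds $1/k$ to the total value and to the loads of its two ends, and changes no other load. Hence the load of $p$ is $\phi_p/k\le c_p$. By induction, the flow on a link is at least $1/k$ times its number of tokens, so it is nonnegative.
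\end{proof}

\begin{obs}\label{obs:immediate}
If a shortcut exists right after a direct step, then the token of this step is removed at once.
\end{obs}
\begin{proof}
We also prove, by induction, that no shortcut exists between iterations of the loop. Since levels never decrease, any shortcut that exists after a direct step must use the link of this step, and this link must have held no token before. The shortcut step therefore removes the new token. Afterwards, every link that holds a token also held one before the iteration, so again no shortcut exists.
\end{proof}

\section{Analysis}\label{sec:analysis}
Fix a moment between two arrivals, and let $m$ be the number of steps performed so far. Define
$$\lambda_p=\frac{\phi_p}{c_p}\in[0,k]\qquad\text{and}\qquad z_p=\frac{\lambda_p}{k}-\frac{2\lambda_p(k-\lambda_p)}{k^3}.$$
The goal of this section is the following lemma.

\begin{lem}\label{lem:basic}
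The vector $z$ is nonnegative, covers every closed link, and has cost at most $(2-4/k^2)\cdot m/k$.
\end{lem}

\subsection{Duality-based Analysis}
For a step $a$, let $\alpha(a)$ and $\beta(a)$ be the levels of its ends in $A$ and in $B$, just before the step. Let $\gap(a)=k-\alpha(a)-\beta(a)$. Direct steps have gap at least $0$, and shortcut steps have gap at least $g$. The key fact, proved in Section~\ref{sec:count}, is that no input can keep almost all gaps at zero.

\begin{lem}\label{lem:gap}
The gaps of the $m$ steps sum to at least $3m$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
The term subtracted in the definition of $z_p$ is at most $\min\{\lambda_p/k,\,1/(2k)\}$, so $z\ge0$. Let $(p,q)$ be closed. If one of its ends has level $k$, then $z$ equals $1$ there. Otherwise $\lambda_p+\lambda_q\ge k+1$, and $z_p+z_q\ge\frac{k+1}{k}-\frac{2}{2k}=1$.

To bound the cost, let $\Phi=\sum_pc_p\lambda_p(k-\lambda_p)$. Incrementing $\phi_p$ changes $\Phi$ by $k-2\lambda_p-1/c_p$. This is at least $k-2\ell_p-2$, because $\lambda_p\le\ell_p+1-1/c_p$. So a step $a$ changes $\Phi$ by at least $2\gap(a)-4$, and Lemma~\ref{lem:gap} gives $\Phi\ge2m$. Since $\sum_p\phi_p=2m$, we get
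\[\sum_pc_pz_p=\frac{2m}{k}-\frac{2\Phi}{k^3}\le\Big(2-\frac4{k^2}\Big)\cdot\frac mk.\qedhere\]
\end{proof}

\subsection{Counting-based Analysis of the Gaps}\label{sec:count}
From a given step we can move back in time along either of its ends. Repeating this $L$ times gives a binary tree of earlier steps. We show that two branches of this tree cannot meet, as they would form a shortcut. If gaps were typically small, then a constant fraction of the branches would survive, and there would be more than $N$ nodes in $A$.

The \emph{index} of a step at its end $p$ is the value of $\phi_p$ just before the step. The steps with end $p$ have the indices $0,1,\dots,\phi_p-1$ there, in chronological order.

\begin{Def}
Let a step $a$ have index $i\ge hc_p$ at its end $p$. The \underline{predecessor} of $a$ at $p$ is the step that has index $i-hc_p$ at $p$. A step is \underline{good} if it is a direct step, its token has not been removed, and its gap is at most $g/L$.
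\end{Def}

So the predecessor at $p$ exists exactly when $p$ had level at least $h$ before $a$. The level of $p$ before the predecessor is then lower by exactly $h$.

A step $a_0$ and signs $\xi\in\{-1,1\}^L$ define a sequence $a_0,a_1,\dots$ as follows. The step $a_t$ is the predecessor of $a_{t-1}$ at its end in $A$ if $\xi_t=-1$, and at its end in $B$ if $\xi_t=1$. The sequence stops early if this predecessor does not exist. We say that $(a_0,\xi)$ \emph{survives} if all of $a_0,\dots,a_L$ exist and are good.

\begin{lem}\label{lem:tree}
For each step $a_0$, there are at most $N$ vectors $\xi$ such that $(a_0,\xi)$ survives.
\end{lem}
\begin{proof}
Otherwise, since $|A|\le N$, two different surviving vectors lead to last steps with the same end in $A$. Let $t$ be the first coordinate in which they differ. Let $a=a_{t-1}$, which is common to both sequences, and let $p\in A$ and $q\in B$ be its ends. One sequence continues to the predecessor $a'$ of $a$ at $p$, and the other to the predecessor $a''$ of $a$ at $q$.

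Consider the links of the steps in positions $t,\dots,L$ of the two sequences. Consecutive steps share a node, and so do the two last steps. Hence these at most $2L$ links form a connected graph that contains $p$ and $q$. It contains a simple path $P$ from $p$ to $q$, whose length is odd and therefore less than $2L$.

Assume that $a'$ is not later than $a''$; the other case is symmetric. Consider the moment right after $a''$. All the steps in question have been performed by then. They are good, so their tokens are in place, and every link of $P$ holds a token. The step $a$ is still to come, so $\ell_p\le\alpha(a)$. If $i$ is the index of $a$ at $q$, then $\phi_q=i-hc_q+1\le i-gc_q$, and so $\ell_q\le\beta(a)-g$. Thus $\ell_p+\ell_q\le k-g$, and $P$ is a shortcut. By Observation~\ref{obs:immediate} the token of $a''$ was removed, which contradicts that $a''$ is good.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gap}]
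Suppose that the gaps sum to less than $3m$. Choose a step $a_0$ and signs $\xi$ uniformly and independently. We bound the probabilities of three events.

\smallskip\noindent\emph{(i) The level $\alpha(a_0)$ is not in $[k/4,3k/4)$.} A node takes part in $c_p$ steps at each level before it moves to the next. So $\Pr[\alpha(a_0)=i]$ is nonincreasing in $i\in\{0,\dots,k-1\}$, and the same holds for $\beta(a_0)$. In particular $\E[\beta(a_0)]\le(k-1)/2$. The average gap is below $3$, so $\E[\alpha(a_0)]>(k-5)/2$. By the monotonicity, $\alpha(a_0)$ is distributed as a uniform element of $\{0,\dots,R-1\}$, for some random $R\in[k]$. Then $\E[R]=2\E[\alpha(a_0)]+1>k-4$, and Markov's inequality for $k-R$ gives $\Pr[R<3k/4]\le16/k\le1/4$. Given any $R\ge3k/4$, the interval $[k/4,3k/4)$ has probability at least $1/2$. Hence event (i) has probability at most $5/8$.

\smallskip\noindent\emph{(ii) The sequence contains a step that is not good.} There are fewer than $3m/g$ shortcut steps, and each removes at most $2L-1$ tokens. Fewer than $3Lm/g$ steps have gap above $g/L$. In total, fewer than $9Lm/g$ steps are not good. Every step is the predecessor of at most one step at each of its two ends. By induction on $t$, it follows that $\Pr[a_t\text{ exists and equals }a]\le1/m$ for every step $a$. Hence event (ii) has probability at most $(L+1)\cdot9L/g\le1/8$.

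\smallskip\noindent\emph{(iii) For some $t\le L$ we have $|\xi_1+\dots+\xi_t|\ge3\sqrt L$.} By Kolmogorov's maximal inequality, this has probability at most $1/9$.

\smallskip
Suppose that none of the three events occurs, and that $a_0,\dots,a_t$ exist. Let $1\le i\le t$. If $\xi_i=-1$, then $\alpha(a_i)=\alpha(a_{i-1})-h$. If $\xi_i=1$, then $\beta(a_i)=\beta(a_{i-1})-h$, which means that $\alpha(a_i)=\alpha(a_{i-1})+h+\gap(a_{i-1})-\gap(a_i)$. All these gaps lie in $[0,g/L]$, so $|\alpha(a_t)-\alpha(a_0)|\le3h\sqrt L+g$. By~\eqref{eq:params},
$$\min\{\alpha(a_t),\beta(a_t)\}\ge\frac k4-3h\sqrt L-g-\frac gL\ge h.$$
So both predecessors of $a_t$ exist. By induction the sequence does not stop early, and $(a_0,\xi)$ survives.

The survival probability is thus at least $1-\frac58-\frac18-\frac19>\frac18$. Then some $a_0$ survives with more than $2^L/8\ge N$ vectors $\xi$, which contradicts Lemma~\ref{lem:tree}.
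\end{proof}

\paragraph{Remark} The values $z_p$ never decrease, so they also solve an online problem. Give each vertex of a graph one node of capacity $1$ on each side, turn each arriving edge into its two links, and assign each vertex the average of its two values. By Lemma~\ref{lem:basic} and Observation~\ref{obs:flow}, this is a $(2-\Omega(1/\log^5n))$-competitive algorithm for online fractional vertex cover under edge arrivals. It complements the lower bound of~\cite{TZ26}.

\section{The Semi-Streaming Algorithm}\label{sec:stream}
Two issues remain: weights and odd cycles. For weights we use the graph unfolding of Kao et al.~\cite{KLST01} (see also~\cite{BDL21}), compressed by merging nearby copies of a vertex. For odd cycles we spread the edges over several independent runs of the basic algorithm, much as the Min-Index algorithm of~\cite{BST19} spreads them over several matchings. We then use the standard fact that fractional matchings with small values nearly satisfy the odd-set constraints.

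Assume for now that the weights are integers in $[U]$, where $U=n^4$. Take the parameters~\eqref{eq:params} with $N=nU$, and let $K=2k^2$ and $\eta=1/K=\Theta(1/\log^5n)$. Partition $[U]$ into \emph{classes}, the nonempty sets of the form $[U]\cap[(1+\eta)^j,(1+\eta)^{j+1})$ for integer $j$. There are at most $U$ classes, and also at most $O(K\log n)$.

For each vertex $v$ and class $I$ we create one node in $A$ and one in $B$, both of capacity $|I|$. We write $A(v,i)$ and $B(v,i)$ for the nodes of $v$ whose class contains $i$. The \emph{links of an edge} $e=\{u,v\}$ are
$$\big(A(u,i),\,B(v,w_e+1-i)\big)\quad\text{and}\quad\big(A(v,i),\,B(u,w_e+1-i)\big),\qquad i\in[w_e].$$
Algorithm~\ref{alg:stream} maintains $K$ separate copies of these nodes, called \emph{layers}, each with its own counters and tokens.

\begin{algorithm}[h]
\caption{The Semi-Streaming Algorithm}\label{alg:stream}
\begin{algorithmic}[1]
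\State $\forall r\in[K]$: $H_r\gets\emptyset$
\For{$e\in E$}
\If{all links of $e$ are closed in all layers}
\State continue \Comment{discard $e$}
\EndIf
\State $r\gets$ the first layer in which some link of $e$ is open
\State process every link of $e$ in layer $r$, using Algorithm~\ref{alg:basic}
\State $H_r\gets H_r\cup\{e\}$
\EndFor
\State\Return a maximum weight matching $M$ of $H=H_1\cup\dots\cup H_K$
\end{algorithmic}
\end{algorithm}

\begin{obs}\label{obs:space}
Algorithm~\ref{alg:stream} uses $O(n\log^{15}n)$ bits and $\poly(n)$ time per edge.
\end{obs}
\begin{proof}
A layer has $O(nK\log n)$ nodes. By Observation~\ref{obs:few}, both $|H_r|$ and the number of links with tokens are $O(nkK\log n)$. Each stored item takes $O(\log n)$ bits, so all layers together take $O(nkK^2\log^2n)=O(n\log^{14.5}n)$ bits. A layer performs at most $nUk$ steps in total. Shortcuts are found by breadth-first search, and $M$ by Edmonds' algorithm, in polynomial time and with a number of words linear in the stored data.
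\end{proof}

A \emph{fractional matching} is a nonnegative vector on the edges with total at most $1$ at each vertex. We first show that each layer, with the help of the stored edges of $M^*$, contains a heavy one.

\begin{lem}\label{lem:layer}
For each $r\in[K]$, the edge set $F_r=H_r\cup(M^*\cap H)$ supports a fractional matching $x^r$ with $w(M^*)\le2(1-4\eta)(1+\eta)\cdot\sum_ew_ex^r_e$.
\end{lem}
\begin{proof}
For the analysis only, continue the run of layer $r$ after the stream ends, by processing the links of all edges in $M^*\cap H$. Now every link of every edge of $M^*$ is closed in this layer, since the links of discarded edges were closed already. Let $m$ and $z$ be as in Lemma~\ref{lem:basic} at this moment. The cost of $z$ is $\sum_{v\in V}\sum_{i\in[U]}(z_{A(v,i)}+z_{B(v,i)})$. The edges of $M^*$ have $2w(M^*)$ links, counted with multiplicity, and these use disjoint pairs of terms of this sum. As $2-4/k^2=2(1-4\eta)$, Lemma~\ref{lem:basic} gives
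\begin{equation}\label{eq:opt}
2w(M^*)\le2(1-4\eta)\cdot m/k.
\end{equation}

Let $x^r$ be a maximum weight fractional matching on $F_r$. By LP duality, there is $y\in\mathbb R_{\ge0}^V$ with $\sum_vy_v=\sum_ew_ex^r_e$ and $y_u+y_v\ge w_e$ for all $e=\{u,v\}\in F_r$. For a class $I$, let $\zeta_I(t)=\min\{1,(t+1-\min I)^+\}$, and give both nodes of vertex $v$ and class $I$ the value $\zeta_I(y_v)$. These values cover the links of every $e=\{u,v\}\in F_r$. Indeed, if $i\in I$ and $w_e+1-i\in I'$, then
$$(y_u+1-\min I)+(y_v+1-\min I')\ge y_u+y_v+1-w_e\ge1,$$
and two numbers with sum at least $1$ keep this property when truncated to $[0,1]$.

For an integer $t\ge0$, the sum $\sum_I|I|\zeta_I(t)$ is the total size of the classes with $\min I\le t$, which is at most $(1+\eta)t$. The sum is linear between consecutive integers, so this bound holds for all real $t\ge0$. Our cover therefore costs at most $2(1+\eta)\sum_vy_v$. All links that arrived in layer $r$ belong to edges of $F_r$. So by Observation~\ref{obs:flow} and weak duality, $m/k\le2(1+\eta)\sum_vy_v$. Substituting this in~\eqref{eq:opt} proves the lemma.
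\end{proof}

\begin{lem}\label{lem:integral}
Algorithm~\ref{alg:stream} is $2(1-4\eta)(1+\eta)^2$-approximate.
\end{lem}
\begin{proof}
Edmonds~\cite{Edm65} proved that a fractional matching is a convex combination of matchings if, for all $t\ge1$, its total inside every set of $2t+1$ vertices is at most $t$. Let $x=\frac1K\sum_rx^r$, a fractional matching on $H$. An edge $e\notin M^*$ belongs to at most one set $F_r$, so $x_e\le\eta$.

Consider a set $S$ of $2t+1$ vertices. Some $v\in S$ is not matched inside $S$ by $M^*$. The at most $2t$ edges of $v$ inside $S$ then have total value at most $2t\eta$. At each other vertex the total is at most $1$. So the total of $x$ inside $S$ is at most $(2t+2t\eta)/2=(1+\eta)t$. Hence $x/(1+\eta)$ is a convex combination of matchings of $H$, and $w(M)\ge\sum_ew_ex_e/(1+\eta)$. The claim now follows from Lemma~\ref{lem:layer}.
\end{proof}

To handle arbitrary weights, we round them relative to the largest weight seen so far, similarly to~\cite{GW19}. This gives our main result.

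\begin{thm}\label{thm:main}
There is a deterministic single-pass algorithm that computes a $\big(2-\Omega(1/\log^5n)\big)$-approximate MWM in general graphs, using $O(n\log^{15}n+\log\log(2W))$ bits and polynomial time per edge.
\end{thm}
\begin{proof}
Let $\Lambda=n^2$. For an integer $j\ge-1$, \emph{run $j$} is Algorithm~\ref{alg:stream} on the weights $\lfloor w_e/\Lambda^j\rfloor$, where edges of rounded weight zero are ignored. We keep run $j$ only while the largest weight seen so far, including that of the current edge, lies in $[\Lambda^j,\Lambda^{j+2})$. So two runs are kept at any time, and their weights lie in $[U]$. A run misses no edge of positive rounded weight before it starts. The space and time bounds follow from Observation~\ref{obs:space}, with $O(\log\log(2W))$ more bits for storing $j$.

At the end we use the run with $\Lambda^{j+1}\le\max_ew_e<\Lambda^{j+2}$. Rounding down to multiples of $\Lambda^j$ lowers $w(M^*)$ by at most $n\Lambda^j/2\le w(M^*)/(2n)$. This costs a factor of at most $1+1/n\le1+\eta$. By Lemma~\ref{lem:integral}, the ratio is at most $2(1-4\eta)(1+\eta)^3\le2e^{-\eta}\le2-\eta$.
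\end{proof}

\paragraph{Unweighted graphs} Here we can take $U=1$, and the space drops to $O(nkK\log n)=O(n\log^{8.5}n)$ bits. If the graph is also bipartite, then fractional matchings can be rounded without loss. One layer then suffices, and the space is $O(n\log^{3.5}n)$ bits.

\section{Lower Bounds}\label{sec:lower}
We now show that both polylogarithmic terms in Theorem~\ref{thm:main} are needed.

\begin{thm}\label{thm:lower}
There is a constant $c>0$ such that the following holds for all large $n$. Consider a randomized single-pass algorithm that, on every $n$-vertex bipartite graph with integer weights at most $\log n$, outputs a $\rho$-approximate MWM with probability at least $2/3$.
\begin{enumerate}
\item[(a)] If $\rho=2-1/\log^{1/10}n$, then it uses at least $n\cdot2^{c\log^{1/10}n}$ bits.
\item[(b)] If $\rho=2+\eps$ with $1/\log^{1/9}n\le\eps\le1/100$, then it uses at least $c\cdot n\log n/\sqrt\eps$ bits. In particular, ratio $2$ requires $\Omega(n\log^{19/18}n)$ bits.
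\end{enumerate}
\end{thm}

The construction builds on earlier ideas. Assadi, Jiang and Xiang~\cite{AJX26b} assign random walks to the vertices, match vertices at the time when their walks peak, and hide this matching among edges that join reflected walks. Using one gadget per round of the stream follows~\cite{Kap21,AJX26a}, and the gadget is a variant of the Ruzsa--Szemer\'edi graphs of~\cite{FLNRRS02,GKK12}. Our addition is the weights. They are a strictly convex function of the walk, plus a small bonus. Convexity makes the bonus worthless on all but a small and unpredictable set of edges, and this pushes the ratio above $2$. The proof below is self-contained.

\subsection{The Hard Instance}
Let $T$ be the square of an even integer, with $100\le\sqrt T\le\log^{1/9}n$, and let the \emph{bonus} $b$ be either $0$ or $100\sqrt T$. Note that $b\le T$. Set
$$D=2^{\lceil\log^{1/10}n\rceil},\qquad\delta=T^{-3/2},\qquad d=\lceil5\delta^{-2}\ln D\rceil.$$

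\paragraph{The gadget} Fix vectors $\nu_1,\dots,\nu_D\in\{-1,1\}^d$ with $|\langle\nu_i,\nu_j\rangle|\le\delta d$ for all $i\ne j$. They exist, since by Hoeffding's inequality random vectors fail with probability at most $D^2e^{-\delta^2d/2}<1$. Let $\Gamma=\mathbb Z_{2d}^d\times\{-1,1\}$. For $j\in[D]$, define a permutation $\pi_j$ of $\Gamma$ and a sign function $\chi_j$ by
$$\pi_j(\gamma,\theta)=(\gamma+\nu_j,-\theta),\qquad
\chi_j(\gamma,\theta)=\begin{cases}\theta&\text{if }\langle\gamma,\nu_j\rangle\bmod2d\in\{0,\dots,d-1\},\\-\theta&\text{otherwise.}\end{cases}$$
Call $(\gamma,\theta)$ \emph{$j$-unsafe} if adding some integer of absolute value at most $\delta d$ moves $\langle\gamma,\nu_j\rangle$ to the other half of $\mathbb Z_{2d}$. This depends only on $\gamma$. At most $4\delta d$ residues have this property, and $\langle\gamma,\nu_j\rangle$ is uniform when $\gamma$ is. So at most a $2\delta$ fraction of $\Gamma$ is $j$-unsafe. As $\langle\nu_j,\nu_j\rangle=d$, the map $\pi_j$ preserves $\chi_j$ everywhere. For $i\ne j$, the map $\pi_i$ negates $\chi_j$ at every point that is not $j$-unsafe.

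\paragraph{The walks} For each $t\in[T]$, draw an independent uniform \emph{secret} $Y_t=(J_t,\sigma_t)\in[D]\times\{-1,1\}$. The \emph{walk} of a point $x=(x_1,\dots,x_T)\in\Gamma^T$ is given by
$$S_0(x)=0,\qquad S_t(x)=S_{t-1}(x)+\sigma_t\prod_{i\le t}\chi_{J_i}(x_i).$$
Call $x$ \emph{unsafe} if some $x_t$ is $J_t$-unsafe, and \emph{safe} otherwise. For fixed secrets and uniform $x$, the walk is a simple random walk, even given the $\gamma$-parts of all coordinates of $x$. So the walk is independent of the event that $x$ is unsafe, which has probability at most $2\delta T$. Let $x^{t,j}$ be $x$ with $x_t$ replaced by $\pi_j(x_t)$. The two properties of the gadget give the following.

\begin{obs}\label{obs:reflect}
If $j=J_t$, then $x$ and $x^{t,j}$ have the same walk. If $j\ne J_t$ and $x$ is safe, then their walks have the same first $t-1$ increments and opposite increments from then on.
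\end{obs}

\paragraph{The stream} For every $x\in\Gamma^T$, the graph has a left \emph{block} and a right block, each of $Q=\lfloor n/(2|\Gamma|^T)\rfloor$ vertices. The remaining vertices are isolated. We have
$$\log|\Gamma|^T=O(Td\log d)=O(\log^{8/9+1/10}n\cdot\log\log n)=o(\log n).$$
So $Q\ge\sqrt n$, and the number of vertices in left blocks is $n'=Q|\Gamma|^T\ge n/4$. For every triple $(t,x,j)$, draw an independent uniform perfect matching between left block $x$ and right block $x^{t,j}$, and call it a \emph{bundle}. Different bundles join different pairs of blocks. All edges of this bundle have weight
$$w_t(x)=\begin{cases}2S_{t-1}(x)^2+b\cdot\mathbf 1[t\le T/2]&\text{if }S_{t-1}(x)\ge0,\\0&\text{otherwise.}\end{cases}$$
This is at most $3T^2\le\log n$. The stream has $T$ rounds, and round $t$ lists the bundles $(t,x,j)$ of positive weight in a fixed order. Note that round $t$ depends on the secrets only through $Y_1,\dots,Y_{t-1}$.

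\begin{Def}
A bundle $(t,x,j)$ and its edges are \underline{special} if $j=J_t$. They are \underline{critical} if $t\le T/2$ and $|S_T(x)-S_{t-1}(x)|<\sqrt b$.
\end{Def}

\subsection{Duality-based Analysis}
The next two lemmas hold for every outcome of the secrets and the bundles. Expectations in their proofs are over a uniform $x\in\Gamma^T$. Let $R(x)=\max_{0\le t<T}S_t(x)$. By the reflection principle, $\Pr[R\ge i]=\Pr[S_{T-1}\ge i]+\Pr[S_{T-1}\le-i-1]$ for all integers $i\ge0$. Thus $R$ is distributed as $|S_{T-1}|-\mathbf 1[S_{T-1}<0]$. Since $\E[S_{T-1}^2]=T-1$ and $\E[(-S_{T-1})^+]\le\sqrt T/2$, we get
\begin{equation}\label{eq:max}
T-2\sqrt T\le\E[R^2]\le T.
\end{equation}

\begin{lem}\label{lem:large}
$w(M^*)\ge n'\cdot(2T-4\sqrt T+b/2)$.
\end{lem}
\begin{proof}
Let $\tau(x)$ be the smallest $t\in[T]$ with $S_{t-1}(x)=R(x)$. By Observation~\ref{obs:reflect}, the map $x\mapsto x^{t,J_t}$ permutes the set $\{x:\tau(x)=t\}$. So the bundles $(\tau(x),x,J_{\tau(x)})$ together form a matching, of weight $n'\cdot(2\E[R^2]+b\Pr[\tau\le T/2])$. Omitting its edges of weight zero leaves a matching of $G$. By time reversal, the sequence $S_0,\dots,S_{T-1}$ is as likely to attain its maximum in its first half as in its second half. Hence $\Pr[\tau\le T/2]\ge1/2$, and~\eqref{eq:max} completes the proof.
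\end{proof}

\begin{lem}\label{lem:small}
If a matching $M$ of $G$ has at most $n'/T^2$ special edges and at most $n'/8$ critical edges, then $w(M)\le n'\cdot(T+7\sqrt T+b/8)$.
\end{lem}
\begin{proof}
Give each vertex $v$ in either block of $x$ the value $y_v=(S_T(x)^+)^2$. If $x$ is unsafe, add $\max_tw_t(x)\le2R(x)^2+b$ to the values in its left block. Since $\E[(S_T^+)^2]=T/2$, the independence noted above and~\eqref{eq:max} give
$$\sum_vy_v\le n'\cdot(T+2\delta T\cdot3T)=n'\cdot(T+6\sqrt T).$$
Consider an edge $e=\{u,v\}$ of $G$ in a bundle $(t,x,j)$ that is not special. We claim that $w_e\le y_u+y_v+b$, and that $w_e\le y_u+y_v$ unless $e$ is critical. This is clear if $x$ is unsafe. Otherwise, let $S=S_{t-1}(x)\ge0$ and $\Delta=|S_T(x)-S|$. By Observation~\ref{obs:reflect},
$$y_u+y_v=(S+\Delta)^2+((S-\Delta)^+)^2\ge2S^2+\Delta^2.$$
Indeed, the sum equals $2S^2+2\Delta^2$ if $\Delta\le S$, and is at least $3S^2+\Delta^2$ if $\Delta>S$. An edge that is not critical has $t>T/2$ or $\Delta^2\ge b$, so the claim follows.

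The special edges of $M$ weigh at most $3T^2\cdot n'/T^2=3n'$ in total. So $w(M)\le\sum_vy_v+bn'/8+3n'$, which implies the stated bound.
\end{proof}

\subsection{Information-based Analysis}
It remains to show that an algorithm with little memory outputs few special and few critical edges. The reason is that it must decide what to remember before these edges are identified. We formalize this with a standard chain-rule argument.

\begin{lem}\label{lem:info}
Let $\Pi=(\Pi_1,\Pi_2,\dots)$ be a finite sequence of independent uniform perfect matchings, between distinct pairs of blocks of size $Q\ge3$. Let $\mu$ be an $s$-bit function of $\Pi$. Let $X$ be independent of $\Pi$, and let it determine a set $\mathcal T$ of indices, with $\Pr[i\in\mathcal T]\le p$ for all $i$. Suppose that a set of vertex pairs is computed from $(\mu,X)$. Then for every $r>0$, the probability that at least $r$ of these pairs join the block pairs indexed by $\mathcal T$, and all such pairs are edges of $\Pi$, is at most
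$$\frac{ps+1}{r\log(Q/e)}.$$
\end{lem}
\begin{proof}
Let $\iota_i=H(\Pi_i)-H(\Pi_i\mid\mu,\Pi_{<i})\ge0$, where $H$ now denotes entropy. By independence and the chain rule, $\sum_i\iota_i=I(\Pi;\mu)\le s$. Since conditioning does not increase entropy, the chain rule also gives $I(\Pi_F;\mu)\le\sum_{i\in F}\iota_i$ for every fixed set $F$. As $X$ is independent of $(\Pi,\mu)$, we get $I(\Pi_{\mathcal T};\mu\mid X)\le ps$.

This mutual information is the KL divergence of the law of $(X,\mu,\Pi_{\mathcal T})$ from the law in which $\Pi_{\mathcal T}$ is drawn afresh. Let $q$ and $q'$ be the probabilities of our event under these two laws. A uniform perfect matching contains $i$ given pairs with probability at most $(e/Q)^i$, because $(Q-i)!/Q!\le(Q!)^{-i/Q}$ for $i\le Q$. So $q'\le(e/Q)^r$. By the data processing inequality, the divergence is at least $q\log(1/q')-1$. Hence $ps\ge qr\log(Q/e)-1$.
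\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let the algorithm use $s$ bits. We may assume that $s\le n\sqrt D$, as otherwise both claims hold. Given $T$ and $b$, which we choose below, fix the algorithm's random bits so that it succeeds with probability at least $2/3$ on our random instance. Let $M$ be its output.

Fix $t$ and condition on $Y_1,\dots,Y_{t-1}$. Let $\Pi$ consist of the bundles of rounds $1,\dots,t$. Let $X$ consist of $Y_t,\dots,Y_T$ and the later bundles. The memory state $\mu$ after round $t$ is a function of $\Pi$, and $M$ is a function of $(\mu,X)$. So Lemma~\ref{lem:info} applies.

First let $\mathcal T$ be the set of special bundles of round $t$, with $p=1/D$ and $r=n'/T^3$. By a union bound over $t$, the probability that the algorithm succeeds and $M$ has more than $n'/T^2$ special edges is at most
\begin{equation}\label{eq:special}
\frac{T^4(s/D+1)}{n'\log(Q/e)}\le4\log n\cdot\Big(\frac1{\sqrt D}+\frac1n\Big)=o(1).
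\end{equation}

For (a), let $b=0$, and let $\sqrt T$ be the largest even integer that is at most $\log^{1/9}n$. There are no critical edges. By~\eqref{eq:special}, on some instance the algorithm succeeds and Lemma~\ref{lem:small} applies. Together with Lemma~\ref{lem:large}, this gives
$$\rho\ge\frac{2T-4\sqrt T}{T+7\sqrt T}\ge2-\frac{18}{\sqrt T}>2-\frac1{\log^{1/10}n},$$
a contradiction. Hence $s>n\sqrt D$ in this case.

For (b), let $\sqrt T=2\lfloor1/(2\eps)\rfloor$ and $b=100\sqrt T$. Then $\max\{100,1/(2\eps)\}\le\sqrt T\le1/\eps$. Suppose that $s<c\cdot n\log n/\sqrt\eps$. We apply Lemma~\ref{lem:info} again, with $t=T/2$, $r=n'/8$ and $\mathcal T$ the set of critical bundles. For a bundle $(t',x,j)$ with $t'\le T/2$, the conditioning fixes both $S_{t'-1}(x)$ and $S_{T/2-1}(x)$. Because of the signs $\sigma_i$, the difference $S_T(x)-S_{T/2-1}(x)$ is a sum of $T/2+1$ independent uniform signs. It takes each value with probability $O(1/\sqrt T)$. So the bundle is critical with probability at most $p=O(\sqrt{b/T})=O(\sqrt\eps)$. The probability that the algorithm succeeds and $M$ has at least $n'/8$ critical edges is therefore at most
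$$\frac{8(ps+1)}{n'\log(Q/e)}=O(c)+o(1),$$
which is below $1/2$ for a small enough absolute constant $c$. By this and~\eqref{eq:special}, on some instance the algorithm succeeds and Lemma~\ref{lem:small} applies. Then
$$\rho\ge\frac{2T+46\sqrt T}{T+20\sqrt T}\ge2+\frac5{\sqrt T}>2+\eps,$$
a contradiction. The bound for ratio $2$ follows by taking $\eps=1/\log^{1/9}n$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AJX26a} S.~Assadi, M.~Jiang and M.~Xiang. Semi-streaming matching in a single pass I: A new framework for lower bounds via blueprints. In \emph{STOC}, 2026. arXiv:2607.14644.
\bibitem{AJX26b} S.~Assadi, M.~Jiang and M.~Xiang. Semi-streaming matching in a single pass II: Greedy is optimal. arXiv:2607.14656, 2026.
\bibitem{BDL21} A.~Bernstein, A.~Dudeja and Z.~Langley. A framework for dynamic matching in weighted graphs. In \emph{STOC}, 2021.
\bibitem{BST19} N.~Buchbinder, D.~Segev and Y.~Tkach. Online algorithms for maximum cardinality matching with edge arrivals. \emph{Algorithmica}, 81, 2019.
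\bibitem{CS14} M.~Crouch and D.~Stubbs. Improved streaming algorithms for weighted matching, via unweighted matching. In \emph{APPROX}, 2014.
\bibitem{Edm65} J.~Edmonds. Maximum matching and a polyhedron with $0,1$-vertices. \emph{J. Res. Nat. Bur. Standards}, 69B, 1965.
\bibitem{ELMS11} L.~Epstein, A.~Levin, J.~Mestre and D.~Segev. Improved approximation guarantees for weighted matching in the semi-streaming model. \emph{SIAM J. Discrete Math.}, 25, 2011.
\bibitem{FKMSZ05} J.~Feigenbaum, S.~Kannan, A.~McGregor, S.~Suri and J.~Zhang. On graph problems in a semi-streaming model. \emph{Theoret. Comput. Sci.}, 348, 2005.
\bibitem{FLNRRS02} E.~Fischer, E.~Lehman, I.~Newman, S.~Raskhodnikova, R.~Rubinfeld and A.~Samorodnitsky. Monotonicity testing over general poset domains. In \emph{STOC}, 2002.
\bibitem{GKMSW19} B.~Gamlath, M.~Kapralov, A.~Maggiori, O.~Svensson and D.~Wajc. Online matching with general arrivals. In \emph{FOCS}, 2019.
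\bibitem{GW19} M.~Ghaffari and D.~Wajc. Simplified and space-optimal semi-streaming for $(2+\eps)$-approximate matching. In \emph{SOSA}, 2019. arXiv:1701.03730.
\bibitem{GKK12} A.~Goel, M.~Kapralov and S.~Khanna. On the communication and streaming complexity of maximum bipartite matching. In \emph{SODA}, 2012.
\bibitem{KLST01} M.-Y.~Kao, T.-W.~Lam, W.-K.~Sung and H.-F.~Ting. A decomposition theorem for maximum weight bipartite matchings. \emph{SIAM J. Comput.}, 31, 2001.
\bibitem{Kap13} M.~Kapralov. Better bounds for matchings in the streaming model. In \emph{SODA}, 2013.
\bibitem{Kap21} M.~Kapralov. Space lower bounds for approximating maximum matching in the edge arrival model. In \emph{SODA}, 2021.
\bibitem{McG05} A.~McGregor. Finding graph matchings in data streams. In \emph{APPROX}, 2005.
\bibitem{PS17} A.~Paz and G.~Schwartzman. A $(2+\eps)$-approximation for maximum weight matching in the semi-streaming model. In \emph{SODA}, 2017. arXiv:1702.04536.
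\bibitem{TZ26} Z.~G.~Tang and Y.~Zhang. A tight bound on online vertex cover under edge arrivals. arXiv:2608.04994, 2026.
\bibitem{Waj26} D.~Wajc. Asymptotically tight fractional online matching under edge arrivals. arXiv:2608.23350, 2026.
\bibitem{WW15} Y.~Wang and S.~C.~Wong. Two-sided online bipartite matching and vertex cover: Beating the greedy algorithm. In \emph{ICALP}, 2015.
\bibitem{Zel08} M.~Zelke. Weighted matching in the semi-streaming model. In \emph{STACS}, 2008.
\end{thebibliography}

\end{document}
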